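\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\makeatletter
\renewcommand{\subsection}{\@startsection{subsection}{2}{\z@}{2ex}{-1ex}{\normalsize\bfseries}}
\makeatother
\numberwithin{equation}{subsection}

\theoremstyle{plain}
\newtheorem*{thm*}{Theorem}
\newtheorem*{prop*}{Proposition}
\newtheorem*{lem*}{Lemma}
\newtheorem*{cor*}{Corollary}

\newcommand{\ms}{\mathscr}
\newcommand{\mc}{\mathcal}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Dh}[1]{\widehat{\ms{D}}^{(#1)}}
\newcommand{\ZCar}{\operatorname{ZCar}}
\newcommand{\Car}{\operatorname{Car}}
\newcommand{\CC}{\operatorname{CC}}
\newcommand{\SSup}{\operatorname{SS}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\tf}{\mathrm{tf}}

\begin{document}
\title{The characteristic cycles of Berthelot and Saito coincide}
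\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a smooth variety over a perfect field of characteristic $p$.
Berthelot attached a cycle on $T^*X$ to a holonomic arithmetic $\ms{D}$-module with Frobenius structure, and Saito attached one to a constructible \'etale sheaf.
We prove that the two cycles are equal whenever an overholonomic module and a sheaf have the same Euler characteristic on every variety over $X$.
This applies to crystalline companions and to local systems with finite monodromy.
It follows that the characteristic cycle of every constructible sheaf is that of a virtual $\ms{D}$-module.
\end{abstract}

\section*{Introduction}
Let $k$ be a perfect field of characteristic $p>0$ and $X$ a smooth quasi-projective variety over $k$.
There are two theories of characteristic cycles on $T^*X$.
\begin{itemize}
\item For a constructible \'etale complex $\mc{F}$, Saito \cite{S1}, building on Beilinson \cite{Bei}, defined the cycle $\CC(\mc{F})$. It is characterized by the total dimensions of the vanishing cycles of $\mc{F}$.
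\item For a holonomic arithmetic $\ms{D}$-module $\ms{M}$ with Frobenius structure, Berthelot \cite{B2} defined the cycle $\ZCar(\ms{M})$. It is the cycle of a coherent sheaf, obtained from $\ms{M}$ by Frobenius descent, reduction modulo $p$ and a good filtration.
\end{itemize}
The first theory grew out of the analogy, due to Deligne and pursued by Kato \cite{Ka}, between wild ramification and irregular singularities.
The second takes place in the same geometry as the first, so one may ask whether the analogy is an identity.
We show that it is.

Let $\ms{M}$ be an overholonomic complex with Frobenius structure on $X$ and $\mc{F}$ a constructible complex, or more generally $\Q$-linear combinations of such objects.
We write $\ms{M}\sim\mc{F}$ if
\[
 \chi_c(Y,g^+\ms{M})=\chi_c(Y_{\bar k},g^*\mc{F})
\]
for every morphism $g\colon Y\to X$ from a quasi-projective $k$-scheme.

\begin{thm*}
If $\ms{M}\sim\mc{F}$, then $\ZCar(\ms{M})=\CC(\mc{F})$ as cycles on $T^*X$.
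\end{thm*}

There is no restriction on $p$, on the dimension, or on the ramification.
The theorem has the following consequences.
\begin{enumerate}
\item Over a finite field, an $\ell$-adic complex and a crystalline companion have the same characteristic cycle (\ref{companion}).
\item Over any perfect field, a local system with finite monodromy and its unit-root isocrystal have the same characteristic cycle. Every constructible complex satisfies $\ms{M}\sim\mc{F}$ for some virtual $\ms{M}$, so all of Saito's cycles are computed by good filtrations (\ref{unitroot}).
\item Berthelot's cycle of an overholonomic module is independent of the Frobenius structure used to define it (\ref{frob}).
\item For a morphism $f$ of smooth projective formal schemes, the cycle $\CC(\mathrm{R}f_*\Lambda)$ is computed by the Gauss--Manin complex of $f$ modulo $p$-torsion, with no transversality assumption (\ref{gm}).
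\end{enumerate}

Our starting point is Abe's paper \cite{A1}, which realizes Serre's Artin character in equal characteristic on $\ell$-adic vanishing cycles and proposes to carry the argument over to $p$-adic cohomology.
We do not treat Serre's conjecture here.
We settle the underlying question of whether the two cohomology theories have the same characteristic cycles.

On curves, the comparison is the equality of irregularity and Swan conductor proved by Matsuda, Tsuzuki and Crew \cite{M,T,Cr}, combined with the computation of Berthelot's cycle by Garnier and Abe--Marmora \cite{AM}.
In higher dimension, the closest work is \cite{A2}.
There Abe extracts from Berthelot's cycle a Swan class of a unit-root isocrystal and compares it with that of Kato and Saito, with resolution of singularities as a hypothesis.
That comparison concerns classes of $0$-cycles on $X$.
For two \'etale sheaves, the analogue of our theorem is due to Saito and Yatagawa \cite{SY}, and the relation $\sim$ is modelled on theirs.
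The recent constructions in \cite{A4,SXY,BXY} do not involve arithmetic $\ms{D}$-modules.
We know of no earlier general comparison of the two cycles in dimension $\geq2$.

Here is an outline of the proof.
The natural approach is to pull back to a pencil of hyperplane sections and push forward to the line.
Direct images behave well for Berthelot's cycle, because they commute with change of level (\S\ref{sec1}).
Inverse images do not commute with change of level in general, and this is the main difficulty.
We avoid it by replacing the pencil with a sequence of projections $\PP^N\dashrightarrow\PP^{N-1}$, each centered at a point where the module is an isocrystal.
The only inverse image needed is the one by the blow-up of that point, and it is harmless.
A conical cycle on $T^*\PP^N$ determines a divisor on the dual projective space, and each projection restricts this divisor to a hyperplane.
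Hence the two divisors agree, by induction from the case of the line.
After a Veronese embedding, the divisor determines the cycle.
This is done in \S\ref{sec2}, and the consequences are derived in \S\ref{sec3}.

\subsection*{Conventions}
\begin{itemize}
\item We put $W:=W(k)$ and $K:=W[1/p]$. Formal schemes are smooth, separated and quasi-compact over $W$, and $X$ denotes the special fiber of $\ms{X}$. The letter $F$ denotes the absolute Frobenius. A Frobenius structure is an isomorphism $F^{s*}\ms{M}\cong\ms{M}$ for some $s\geq1$.
\item $\Lambda$ is a finite field of characteristic $\ell\neq p$. The characteristic cycle of a $\overline{\Q}_\ell$-complex is that of the reduction of a lattice (cf.\ \cite[\S5]{UYZ}). Reduction preserves Euler characteristics.
\item For a proper morphism $f\colon X\to Y$ of smooth varieties, we use the maps
\[
 T^*X\xleftarrow{\ df\ }X\times_YT^*Y\xrightarrow{\ \pr\ }T^*Y.
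\]
For a closed conical subset $C$ and a conical cycle $A$, we put $f_\circ C:=\pr(df^{-1}C)$ and $f_!A:=\pr_*df^!A$. We write $A^\circ$ for the restriction of $A$ to the complement of the zero section.
\end{itemize}

\section{Characteristic cycles of arithmetic $\ms{D}$-modules}
\label{sec1}

\subsection{}
\label{def}
We recall the definition from \cite[\S5]{B2}.
Let $\ms{X}$ be a formal scheme of relative dimension $n$.
A good filtration on a coherent $\ms{D}^{(0)}_X$-module $\ms{N}$ gives a coherent sheaf $\gr\ms{N}$ on $T^*X$, whose support is denoted by $\Car(\ms{N})$.
For closed $C\supset\Car(\ms{N})$, its class in the Grothendieck group $G_0(C)$ of coherent sheaves is independent of the filtration and additive in $\ms{N}$.
The functor $F^{m*}$ is an equivalence from coherent $\ms{D}^{(0)}_X$-modules to coherent $\ms{D}^{(m)}_X$-modules \cite[2.3.6]{B1}.
For $\ms{E}=F^{m*}\ms{N}$ we put $\gr\ms{E}:=\gr\ms{N}$ and $\Car(\ms{E}):=\Car(\ms{N})$.

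Let $\ms{M}$ be a coherent $\ms{D}^\dag_{\ms{X},\Q}$-module with an $s$-th Frobenius structure.
Fix a multiple $m\geq0$ of $s$, with $m>0$ if $p=2$.
By \cite[4.5.4]{B1}, $\ms{M}$ and its Frobenius structure come from a unique coherent $\Dh{m}_{\ms{X},\Q}$-module $\ms{M}^{(m)}$ equipped with an isomorphism
\begin{equation}
\label{descent}
 \Dh{m+s}_{\ms{X},\Q}\otimes\ms{M}^{(m)}\cong F^{s*}\ms{M}^{(m)}.
\end{equation}
We call a $p$-torsion-free coherent $\Dh{m}_{\ms{X}}$-module $\ms{L}$ with $\ms{L}_\Q=\ms{M}^{(m)}$ a \emph{lattice} of $\ms{M}$.
One puts $\Car(\ms{M}):=\Car(\ms{L}/p)$, and calls $\ms{M}$ holonomic if this set has dimension $\leq n$.
In that case $\ZCar(\ms{M})$ is the $n$-dimensional cycle of $\gr(\ms{L}/p)$.
It is independent of $m$ and $\ms{L}$, additive in exact sequences, and compatible with \'etale pull-back.
For a convergent $F$-isocrystal, $\Car$ is contained in the zero section.
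For complexes one takes the alternating sum over the cohomology modules.

\subsection{}
\label{torsion}
The following standard lemma will be used twice.
Let $\ms{R}$ be a sheaf of rings whose coherent modules form a noetherian abelian category, and let $t$ be a central non-zero-divisor.
For a coherent module $H$, let $H_{\tf}$ be its quotient by the $t$-power torsion.

\begin{lem*}
Let $\mc{S}$ be a Serre subcategory of the coherent $\ms{R}/t$-modules, and let $E\in D^{\mathrm b}_{\mathrm{coh}}(\ms{R})$.
Assume that the cohomology of $E/t:=\ms{R}/t\otimes^{\mathbb L}E$ lies in $\mc{S}$.
Then $H^i(E)_{\tf}/t$ lies in $\mc{S}$ for all $i$, and
\[
 \sum(-1)^i[H^i(E/t)]=\sum(-1)^i[H^i(E)_{\tf}/t]\qquad\text{in }K_0(\mc{S}).
\]
\end{lem*}
\begin{proof}
Put $H^i:=H^i(E)$, and let $T^i$ be its $t$-power torsion.
We have exact sequences
\[
 0\to H^i/t\to H^i(E/t)\to T^{i+1}[t]\to0,\qquad
 0\to T^i/t\to H^i/t\to H^i_{\tf}/t\to0,
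\]
so all their terms lie in $\mc{S}$.
It remains to see that $[T[t]]=[T/t]$ for $T=T^i$.
The modules $t^jT/t^{j+1}T$ are quotients of $T/t$ and vanish for large $j$.
The equality follows by summing over $j$ the exact sequences
\[
 0\to(t^jT)[t]/(t^{j+1}T)[t]\to t^jT/t^{j+1}T\xrightarrow{\ t\ }t^{j+1}T/t^{j+2}T\to0.\qedhere
\]
\end{proof}

\subsection{}
\label{push}
The next proposition comes from the argument of Laumon \cite{L}, which was used in this setting by Berthelot \cite[5.4.4]{B2} and Abe \cite{A2}.
We include the proof because we need to keep track of supports.

\begin{prop*}
Let $f\colon\ms{X}\to\ms{Y}$ be a proper morphism of formal schemes, and $\ms{M}$ a coherent module with Frobenius structure on $\ms{X}$.
Let $\ms{L}$ be a lattice of $\ms{M}$ and $C:=\Car(\ms{M})$.
Then $\ms{L}_i:=H^i(f^{(m)}_+\ms{L})_{\tf}$ is a lattice of $H^i(f_+\ms{M})$, we have $\Car(\ms{L}_i/p)\subset f_\circ C$, and
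\begin{equation}
\label{RR}
 \sum(-1)^i[\gr(\ms{L}_i/p)]=\mathrm{R}\pr_*\,\mathrm{L}df^*[\gr(\ms{L}/p)\otimes\omega_{X/Y}]\qquad\text{in }G_0(f_\circ C).
\end{equation}
\end{prop*}
\begin{proof}
We use the following properties of the direct image of level $m$ for a proper morphism (\cite[3.4.4]{B1}, \cite[\S\S2.4, 3.5, 4.3]{B2}).
It preserves coherence.
It commutes with derived reduction modulo $p$ and with Frobenius pull-back.
After tensoring with $\Q$, it commutes with extension of scalars to a higher level and to $\ms{D}^\dag$, and these extensions are flat.
Hence \eqref{descent} induces an isomorphism of the same kind for $H^i(f^{(m)}_+\ms{L})_\Q$, which gives the Frobenius structure of $H^i(f_+\ms{M})$.
This proves the first assertion.

Write $\ms{L}/p=F^{m*}\ms{N}$ and choose a good filtration on $\ms{N}$.
Let $\ms{R}_X$ and $\ms{R}_Y$ be the Rees rings of the order filtrations on $\ms{D}^{(0)}_X$ and $\ms{D}^{(0)}_Y$, with parameter $\hbar$.
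Let $E$ be the direct image of the Rees module of $\ms{N}$, formed with the Rees module of the transfer bimodule.
It is a bounded complex of graded $\ms{R}_Y$-modules.
Its cohomology is coherent, as one sees by resolving by modules induced from coherent $\mc{O}_X$-modules.
Its specializations are
\[
 E/(\hbar-1)=f^{(0)}_+\ms{N},\qquad
 E/\hbar=\mathrm{R}\pr_*\,\mathrm{L}df^*(\gr\ms{N}\otimes\omega_{X/Y}),
\]
and the second is supported on $f_\circ C$.
The quotient of $H^i(E)$ by its $\hbar$-power torsion is the Rees module of a good filtration on $H^i(f^{(0)}_+\ms{N})$.
Lemma \ref{torsion} with $t=\hbar$ therefore shows that $\Car H^i(f^{(0)}_+\ms{N})\subset f_\circ C$, and that $\sum(-1)^i[\gr H^i(f^{(0)}_+\ms{N})]$ is the right side of \eqref{RR}.

Now apply the lemma to $f^{(m)}_+\ms{L}$ with $t=p$, taking for $\mc{S}$ the coherent $\ms{D}^{(m)}_Y$-modules with $\Car\subset f_\circ C$.
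This is allowed because $(f^{(m)}_+\ms{L})/p=F^{m*}f^{(0)}_+\ms{N}$.
Applying $\gr$ to the resulting identity gives \eqref{RR}.
\end{proof}

\subsection{}
\label{twocases}
We need two special cases at the level of cycles.

\begin{cor*}
In the situation of Proposition \ref{push}, assume that $\ms{M}$ is holonomic, and put $n:=\dim X$.
\begin{enumerate}
\item If $f$ is a closed immersion, then $\ZCar(f_+\ms{M})=f_!\ZCar(\ms{M})$.
\item Let $f$ be smooth of relative dimension $1$, so that $E:=X\times_YT^*Y$ is a Cartier divisor in $T^*X$. Assume that $E$ contains no $n$-dimensional component of $C$ outside the zero section. Then
\[
 \ZCar(f_+\ms{M})^\circ=\pr_*\bigl(E\cdot\ZCar(\ms{M})^\circ\bigr).
\]
\end{enumerate}
\end{cor*}
\begin{proof}
In the first case $df$ is smooth and $\pr$ is a closed immersion, so we simply compare generic multiplicities in \eqref{RR}.

In the second case we remove the zero sections, which correspond to each other under $\pr$.
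Then $C\cap E$ and its image have dimension $\leq n-1$.
Locally $\mathrm{L}df^*$ is the cone of multiplication by an equation of $E$.
Hence the $(n-1)$-cycle of $\mathrm{L}df^*\gr(\ms{L}/p)$ is $E\cdot\ZCar(\ms{M})^\circ$ by \cite[Lemma A.2.7]{Fu}.
For a sheaf of dimension $\leq n-1$, the $(n-1)$-cycle of its proper direct image is the direct image of its $(n-1)$-cycle.
Again we conclude by comparing generic multiplicities in \eqref{RR}.
\end{proof}

\subsection{}
\label{six}
For a quasi-projective $k$-scheme $X$, let $K_p(X)$ be the Grothendieck group, tensored with $\Q$, of overholonomic complexes with Frobenius structure on $X$.
We pass to the limit over $s$.
We use the following facts, due to Caro, Caro--Tsuzuki and Abe--Caro \cite{C1,CT,AC}; see also the summary in \cite[\S1.1]{A3}.

There are functors $f^+$, $f_+$ and $f_!$, with $f_!\cong f_+$ for proper $f$.
They satisfy the base change isomorphism $g^+f_!\cong f'_!g'^+$, the localization triangle, and invariance under universal homeomorphisms.
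For morphisms of proper formal schemes, $f_+$ is Berthelot's functor.
Overholonomic modules with Frobenius structure are holonomic.
On a smooth variety, their restrictions to some dense open subset are overconvergent $F$-isocrystals.
We call a complex with such cohomology \emph{smooth}; the functors $f^+$ preserve smoothness.
The constant object $K_X$ on a smooth variety of dimension $n$ is $\mc{O}[-n]$, so that modules correspond to perverse sheaves.
Euler characteristics are computed with dimensions over $K$.

For smooth $X$, the cycle $\ZCar$ is defined on $K_p(X)$ by means of local liftings of $X$.
By Corollary \ref{twocases}.1, it is compatible with closed immersions.

\subsection{}
\label{curves}
Let $X$ be a smooth projective curve, and let $\ms{M}\in K_p(X)$ be smooth on a dense open subset $U$.
For a closed point $x$, put $r_x:=\chi_c(x,\ms{M})/\deg x$, and let $r$ be the common value of $r_x$ on $U$.
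Let $s_x$ be the irregularity of $\ms{M}|_U$ at $x$, extended additively with the same signs as $r$.
We have
\begin{align}
\label{curveCC}
 \ZCar(\ms{M})&=-r\,[T^*_XX]-\sum_{x\notin U}(r-r_x+s_x)\,[T^*_xX],\\
\label{GOS}
 \chi_c(U,\ms{M})&=r\,\chi_c(U_{\bar k})-\sum_{x\notin U}\deg(x)\,s_x;
\end{align}
see \cite[\S\S2.3, 4.1]{AM}.
The number $s_x$ is unchanged by \'etale pull-back.
It becomes zero after any sufficiently large finite separable extension of the local field at $x$, by the $p$-adic local monodromy theorem \cite{Ke1}.

\section{Comparison with \'etale sheaves}
\label{sec2}

\subsection{}
\label{etale}
Let $K_\ell(X)$ be the Grothendieck group of $D^{\mathrm b}_{\mathrm c}(X,\Lambda)$, tensored with $\Q$.
We use the following properties of $\CC$ on smooth varieties.
\begin{itemize}
\item It is additive, \'etale local and supported on the singular support $\SSup$, which has dimension $\leq\dim X$. It is a multiple of the zero section on the locus where the cohomology sheaves are locally constant. It commutes with direct images by closed immersions \cite[\S5]{S1}.
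\item On curves, \eqref{curveCC} and \eqref{GOS} hold with $s_x$ the Swan conductor, by \cite[Lemma 5.11]{S1} and the Grothendieck--Ogg--Shafarevich formula.
\item If $f\colon X\to Y$ is a morphism of smooth projective varieties and $\dim f_\circ\SSup(\mc{F})\leq\dim Y$, then $\CC(\mathrm{R}f_*\mc{F})=f_!\CC(\mc{F})$ \cite[Theorem 2.2.5]{S2}.
\end{itemize}

The relation $\sim$ between $K_p(X)$ and $K_\ell(X)$ is clearly preserved by inverse images.
It is preserved by $f_!$, by base change in both theories.
It is also preserved by finite extensions of $k$, and both characteristic cycles commute with such extensions.
We shall therefore extend $k$ freely.

\subsection{}
\label{line}
We begin with the line.
Isolating one local term by a covering is a classical device, used for instance in \cite{S2}.

\begin{lem*}
The theorem holds for $X=\PP^1$.
\end{lem*}
\begin{proof}
Choose a finite set $S$, which we may assume to consist of rational points, outside which both objects are smooth.
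Testing $\sim$ on points shows that $r$ and all $r_x$ agree.
By \eqref{curveCC}, it suffices to show that $\delta_x:=s_x(\ms{M})-s_x(\mc{F})$ vanishes for every $x\in S$.
Testing $\sim$ on $\PP^1\setminus S$ and using \eqref{GOS}, we get $\sum_{x\in S}\delta_x=0$.

Fix $x\in S$.
Choose a finite separable extension $E$ of the local field at $x$, of degree $e$, over which all constituents of $\ms{M}$ and $\mc{F}$ have no wild ramification.
By weak approximation and Krasner's lemma, there is a covering $Y\to\PP^1$ of degree $e$ which induces $E$ at $x$ and splits completely over $S\setminus\{x\}$.
Test $\sim$ on the inverse image of $\PP^1\setminus S$ in $Y$.
The point above $x$ contributes zero to the difference of the two formulas \eqref{GOS}, so $e\sum_{x'\neq x}\delta_{x'}=0$.
Hence $\delta_x=0$.
\end{proof}

\subsection{}
\label{projection}
Let $P=\PP^N$, and let $P^\vee$ be the dual space.
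We identify $\PP(T^*P)$ with the variety $Q$ of pairs $(x,H)$ with $x\in H$, and write $\rho\colon Q\to P^\vee$ for the projection.
A conical $N$-cycle $A$ on $T^*P$ gives an $(N-1)$-cycle $\PP(A)$ on $Q$, which depends only on $A^\circ$.
We put
\[
 \disc(A)=\disc(A^\circ):=\rho_*\PP(A).
\]
This is a divisor on $P^\vee$.

Let $N\geq2$ and $o\in P(k)$.
Let $\pi\colon\widetilde P\to P$ be the blow-up at $o$, and $q\colon\widetilde P\to P'=\PP^{N-1}$ the projection from $o$, which is a $\PP^1$-bundle.
The dual of $P'$ is the hyperplane $o^\perp\subset P^\vee$ consisting of the hyperplanes through $o$.
Put $E:=\widetilde P\times_{P'}T^*P'\subset T^*\widetilde P$.

\begin{lem*}
Let $C\subset T^*P$ be a closed conical subset of dimension $\leq N$.
Assume that $o$ is not in the image of $\PP(C)$ in $P$, and that $o^\perp$ contains the image of no irreducible component of $\PP(C)$.
View $C^\circ$ as a subset of $T^*\widetilde P$ by means of $\pi$.
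Then $E$ contains no component of $C^\circ$, and for every conical $N$-cycle $A$ supported on $C$ we have
\[
 \disc\bigl(\pr_*(E\cdot A^\circ)\bigr)=\disc(A)\cdot o^\perp
\]
as divisors on $o^\perp$.
\end{lem*}
\begin{proof}
Let $(x,H)\in Q$ with $x\neq o$.
The conormal line of $H$ at $x$ comes from $P'$ if and only if $o\in H$.
This is a non-trivial linear condition on the fiber of $Q$ at $x$.
Thus, over $P\setminus\{o\}$, we have $\PP(E)=\rho^*o^\perp$ as Cartier divisors.
This gives the first assertion.
The map $\PP(E)\to\PP(T^*P')$ sends $(x,H)$ to $(q(x),H)$, so its composite with the projection to $P'^\vee=o^\perp$ is $\rho$.
The left side of the formula is therefore $\rho_*(\rho^*o^\perp\cdot\PP(A))$, and we apply the projection formula.
The result is an equality of cycles, since $\rho(\PP(C))\cap o^\perp$ has dimension $\leq N-2$.
\end{proof}

\subsection{}
\label{key}
The following is the main step.

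\begin{prop*}
If $\ms{M}\sim\mc{F}$ on $P=\PP^N$, with $N\geq1$, then $\disc\ZCar(\ms{M})=\disc\CC(\mc{F})$.
\end{prop*}
\begin{proof}
We use induction on $N$, the case $N=1$ being Lemma \ref{line}.
Let $N\geq2$, and assume that
\[
 \Delta:=\disc\ZCar(\ms{M})-\disc\CC(\mc{F})
\]
is not zero.
Write $\ms{M}$ and $\mc{F}$ as combinations of finitely many modules and sheaves.
Let $U\subset P$ be a dense open subset on which all of these are smooth.
Let $C$ be the union of their characteristic varieties and singular supports.
Over $U$, the set $C$ lies in the zero section.

After a finite extension of $k$, we can choose $o\in U(k)$ with the following two properties.
The hyperplane $o^\perp$ contains the image of no geometric component of $\PP(C)$.
It also contains no geometric component of the intersection of two distinct geometric components of $\Delta$.
Indeed, these conditions exclude finitely many proper linear subspaces of $P$.
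Each component of $\Delta$ then meets $o^\perp$ in a non-empty divisor, and these divisors have no common components.
Hence
\begin{equation}
\label{nonzero}
 \Delta\cdot o^\perp\neq0.
\end{equation}

Lift $o$ to a $W$-point, so that $\pi$ and $q$ lift to morphisms of projective formal schemes.
The constituents of $\pi^+\ms{M}$ and $\pi^*\mc{F}$ are smooth on $\pi^{-1}(U)$, and $\pi$ is an isomorphism outside the exceptional divisor.
So their characteristic varieties and singular supports lie in the union of $C^\circ$ and the zero section, and
\[
 \ZCar(\pi^+\ms{M})^\circ=\ZCar(\ms{M})^\circ,\qquad \CC(\pi^*\mc{F})^\circ=\CC(\mc{F})^\circ.
\]
By Lemma \ref{projection}, $E$ contains no component of $C^\circ$.
Thus Corollary \ref{twocases}.2 applies to $q$.
Saito's direct image theorem recalled in \ref{etale} applies as well, since $C^\circ\cap E$ has dimension $\leq N-1$ and the zero section maps to the zero section.
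Put $\ms{M}':=q_+\pi^+\ms{M}$ and $\mc{F}':=\mathrm{R}q_*\pi^*\mc{F}$.
We obtain
\[
 \ZCar(\ms{M}')^\circ=\pr_*\bigl(E\cdot\ZCar(\ms{M})^\circ\bigr),\qquad
 \CC(\mc{F}')^\circ=\pr_*\bigl(E\cdot\CC(\mc{F})^\circ\bigr).
\]
By Lemma \ref{projection} again,
\[
 \disc\ZCar(\ms{M}')-\disc\CC(\mc{F}')=\Delta\cdot o^\perp.
\]
Since $\ms{M}'\sim\mc{F}'$ on $\PP^{N-1}$, the left side vanishes by induction.
This contradicts \eqref{nonzero}.
\end{proof}

\subsection{}
\label{veronese}
To recover a cycle from its divisor, we use Beilinson's argument with the Veronese embedding \cite[\S4]{Bei}.

\begin{lem*}
Let $v\colon\PP^n\to\PP^N$ be the Veronese embedding of degree $3$, with $n\geq1$.
Then $A\mapsto\disc(v_!A)$ is injective on conical $n$-cycles on $T^*\PP^n$.
\end{lem*}
\begin{proof}
We may assume that $k$ is algebraically closed.
Let $C$ be an irreducible conical subset of dimension $n$, possibly the zero section.
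Then $\PP(v_![C])$ is the cycle of the irreducible $(N-1)$-dimensional variety
\[
 Z_C=\{(x,[h])\mid h\text{ a non-zero cubic form},\ h(x)=0,\ dh(x)\in C\}.
\]
Let $C'$ be another such subset, possibly equal to $C$.
Cubic forms realize arbitrary $1$-jets at two distinct points.
Hence the triples $(x,x',[h])$ with $x\neq x'$, $(x,[h])\in Z_C$ and $(x',[h])\in Z_{C'}$ form a set of dimension at most
\[
 2n+(N+1)-2(n+1)-1=N-2.
\]
Taking $C'=C$, we see that $\rho$ is generically injective on $Z_C$.
So $\rho_*[Z_C]$ is a positive multiple of a prime divisor $D_C$.
If $C\neq C'$, then $Z_C\cap Z_{C'}$ also has dimension $\leq N-2$, and it follows that $D_C\neq D_{C'}$.
The lemma follows.
\end{proof}

\subsection{Proof of the main theorem.}
Choose an immersion $j\colon X\to\PP^n$ with $n\geq1$, and let $v$ be as in \ref{veronese}.
We have $v_+j_!\ms{M}\sim v_*j_!\mc{F}$.
Proposition \ref{key} and the compatibility of both cycles with closed immersions give
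\[
 \disc\bigl(v_!\ZCar(j_!\ms{M})\bigr)=\disc\bigl(v_!\CC(j_!\mc{F})\bigr).
\]
By Lemma \ref{veronese}, $\ZCar(j_!\ms{M})=\CC(j_!\mc{F})$.
Restrict to an open subset of $\PP^n$ in which $X$ is closed, and let $i$ be the resulting closed immersion.
We get $i_!\ZCar(\ms{M})=i_!\CC(\mc{F})$, and $i_!$ is injective on cycles.\qed

\section{Applications}
\label{sec3}
In this section $X$ is smooth and quasi-projective.
We fix an isomorphism of fields $\overline{\Q}_p\cong\overline{\Q}_\ell$.

\subsection{}
\label{companion}
Let $k=\mathbb{F}_q$, and let $L$ be a finite extension of $K$.
Let $\ms{M}$ be an overholonomic complex with coefficients in $L$ and an $L$-linear $q$-th power Frobenius structure.
Its cycle over $L$ is $\ZCar_L(\ms{M}):=\ZCar(\ms{M})/[L:K]$.
A $\overline{\Q}_\ell$-complex $\mc{F}$ is a \emph{companion} of $\ms{M}$ if the two have the same Frobenius traces at all points of $X$ over all finite extensions of $k$.

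\begin{cor*}
\begin{enumerate}
\item If $\mc{F}$ is a companion of $\ms{M}$, then $\ZCar_L(\ms{M})=\CC(\mc{F})$. If moreover $\ms{M}$ is a module and $\mc{F}$ is perverse, then $\Car(\ms{M})$ is the support of $\CC(\mc{F})$.
\item Over a finite field, every $\ms{M}\in K_p(X)$ satisfies $\ms{M}\sim\mc{F}$ for some virtual constructible sheaf $\mc{F}$.
\end{enumerate}
\end{cor*}
\begin{proof}
For every $g\colon Y\to X$, the $L$-functions of $g^+\ms{M}$ and $g^*\mc{F}$ agree.
By the trace formulas of the two theories (see \cite[Appendix]{A3} for the $p$-adic one), the degree of this rational function is $-\chi_c$ in each of them.
Hence $\ms{M}\sim[L:K]\,\mc{F}$, and the theorem gives the equality of cycles.
The assertion on supports follows because $\Car(\ms{M})$ is equidimensional \cite{C2}.

For the second part, d\'evissage reduces us to an overconvergent $F$-isocrystal on a smooth connected subvariety.
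Replacing it by a sum of Frobenius pull-backs multiplies all Euler characteristics by the same positive integer.
So we may assume that its Frobenius structure is for the $q$-th power.
After an extension of coefficients, its irreducible constituents have determinant of finite order up to a constant twist.
Such isocrystals have $\ell$-adic companions \cite{AE,Ke2}, and constant twists do not change Euler characteristics.
\end{proof}

\subsection{}
\label{traces}
We return to an arbitrary perfect field.
The following fact is well known, and we recall the proof.

\begin{lem*}
Let a finite group $G$ act on a quasi-projective $k$-scheme $Y$ by $k$-automorphisms.
For $\sigma\in G$, the alternating traces of $\sigma$ on the compactly supported cohomology of $K_Y$ and on $H^*_c(Y_{\bar k},\Q_\ell)$ are the same rational number.
\end{lem*}
\begin{proof}
We use induction on $\dim Y$, and extend $k$ freely.
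Both virtual characters are additive in $Y$, compatible with induction from subgroups, and invariant under universal homeomorphisms.
So we may assume that $Y$ is geometrically integral and that $G$ acts faithfully, and we may shrink $Y$.
By \cite[Theorem 7.3]{dJ}, there are a surjection $G'\to G$ of finite groups with kernel $G''$, a smooth projective $G'$-variety $Y'$, and a stable dense open subset $Y'_0$ on which $G''$ acts freely, together with an equivariant universal homeomorphism $Y'_0/G''\to Y$.
On $Y'$ the $p$-adic cohomology is crystalline cohomology, and both traces equal the intersection number of the graph with the diagonal.
By induction the lemma holds for $Y'\setminus Y'_0$, hence for $Y'_0$.
Taking $G''$-invariants proves it for $Y$.
\end{proof}

In particular $K_Y\sim\Lambda_Y$, and therefore $g_!K_Y\sim\mathrm{R}g_!\Lambda_Y$ for every $g\colon Y\to X$.

\subsection{}
\label{unitroot}
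Let $j\colon U\to X$ be a smooth locally closed subvariety, and $h\colon V\to U$ a finite \'etale Galois covering with group $G$.
Let $\tau$ be a representation of $G$ over a finite extension $L$ of $\Q_p$.
It defines a $\overline{\Q}_\ell$-local system $\mc{F}_\tau$ on $U$.
It also defines the object
\[
 \ms{M}_\tau:=(h_+K_V\otimes_{\Q_p}\tau)^G,
\]
which is the unit-root overconvergent $F$-isocrystal of $\tau$, placed in degree $\dim U$.

\begin{cor*}
We have $\ZCar(j_!\ms{M}_\tau)=[L:\Q_p]\,\CC(j_!\mc{F}_\tau)$.
For every constructible complex $\mc{F}$ on $X$, there is a $\Q$-linear combination $\ms{M}$ of objects $j_!\ms{M}_\tau$ with $\ms{M}\sim\mc{F}$, and hence with $\ZCar(\ms{M})=\CC(\mc{F})$.
\end{cor*}
\begin{proof}
Let $Y\to U$ be a morphism, and let $t(\sigma)\in\Q$ be the common trace of Lemma \ref{traces} for $Y\times_UV$.
The number $|G|^{-1}\sum_\sigma t(\sigma)\operatorname{Tr}_L\tau(\sigma)$ is the integer $\chi_c(Y_{\bar k},\mc{F}_\tau)$.
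Its trace from $L$ to $\Q_p$ is $\chi_c(Y,\ms{M}_\tau)$.
Thus $j_!\ms{M}_\tau\sim[L:\Q_p]\,j_!\mc{F}_\tau$, and the first assertion follows from the theorem.

The group $K_\ell(X)$ is generated by extensions by zero of local systems on smooth subvarieties.
Each such local system comes from a modular representation of a finite group.
That representation is the reduction of a virtual representation in characteristic zero \cite[Theorem 33]{Se}.
This proves the second assertion.
\end{proof}

\subsection{}
\label{frob}
The module $\ms{M}^{(m)}$ in \ref{def} is constructed from the Frobenius structure.
On curves, Abe and Marmora \cite[\S1.5]{AM} gave a definition of the cycle that does not use this structure.
In every dimension we have the following.

\begin{cor*}
The cycle $\ZCar(\ms{M})$ of an overholonomic complex with Frobenius structure on $X$ depends only on the numbers $\chi_c(Y,g^+\ms{M})$.
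In particular, it is independent of the Frobenius structure.
\end{cor*}
\begin{proof}
If $\ms{M}_1$ and $\ms{M}_2$ give the same numbers, then $\ms{M}_1-\ms{M}_2\sim0$.
Apply the theorem with $\mc{F}=0$.
Euler characteristics do not involve the Frobenius structure.
\end{proof}

\subsection{}
\label{gm}
For a coherent $\ms{D}^{(m)}_X$-module $\ms{E}$ with $\dim\Car(\ms{E})\leq\dim X$, let $z(\ms{E})$ be the cycle of $\gr\ms{E}$ in dimension $\dim X$.

\begin{cor*}
Let $f\colon\ms{Y}\to\ms{X}$ be any morphism of smooth projective formal schemes, and let $d:=\dim Y$.
Put $m=0$ if $p$ is odd and $m=1$ if $p=2$.
Then
\[
 \CC(\mathrm{R}f_*\Lambda[d])=\sum_i(-1)^i\,z\bigl(H^i(f^{(m)}_+\mc{O}_{\ms{Y}})_{\tf}/p\bigr),
\]
where $\tf$ denotes the quotient by the $p$-power torsion.
\end{cor*}
\begin{proof}
By \ref{traces}, we have $f_+\mc{O}_{\ms{Y},\Q}\sim\mathrm{R}f_*\Lambda[d]$.
The module $\mc{O}_{\ms{Y}}$ is a lattice of $\mc{O}_{\ms{Y},\Q}$.
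By Proposition \ref{push}, the modules $H^i(f^{(m)}_+\mc{O}_{\ms{Y}})_{\tf}$ are lattices of the holonomic modules $H^i(f_+\mc{O}_{\ms{Y},\Q})$.
The right side is therefore $\ZCar(f_+\mc{O}_{\ms{Y},\Q})$, and the theorem applies.
\end{proof}

\section{Concluding remarks}

\subsection{}
In characteristic $p$, the set $f_\circ(T^*_YY)$ can have dimension larger than $\dim X$.
Saito's direct image conjecture, proved by Abe \cite{A4} up to $p$-power torsion, then describes $\CC(\mathrm{R}f_*\Lambda)$ only modulo rational equivalence.
Corollary \ref{gm} determines the cycle itself, and Proposition \ref{push} shows where the excess goes.
The reduction of the Gauss--Manin complex modulo $p$ may have a characteristic variety of excess dimension.
The excess comes from the $p$-torsion in its cohomology, whose contributions cancel by Lemma \ref{torsion}.

\subsection{}
By \ref{companion} and \ref{unitroot}, over a finite field each object of either theory is related by $\sim$ to a virtual object of the other.
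Over a general perfect field we have proved this only for \'etale objects.
It would be interesting to know whether every overconvergent $F$-isocrystal has the Euler characteristics of a virtual \'etale sheaf.

\end{document}
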